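\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}

\newcommand{\mbC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\gfr}{\mathfrak g}
\newcommand{\of}{\overline f}
\newcommand{\og}{\overline g}
\newcommand{\oF}{\overline F}
\newcommand{\oG}{\overline G}
\newcommand{\oH}{\overline H}
\newcommand{\eps}{\varepsilon}
\def\d{\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
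\numberwithin{equation}{section}

\title[Quantum Drinfeld--Sokolov hierarchies]{Quantum Drinfeld--Sokolov hierarchies of all simple Lie algebras: trace formula, uniqueness and anomaly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the quantization of the Drinfeld--Sokolov hierarchy, with its first Poisson structure, for every simple Lie algebra. Up to linear recombination there is exactly one homogeneous quantization. It obeys the double ramification recursion, and its generating Hamiltonian is given in terms of the classical one by a closed formula, whose main term is the Adler trace of $A\log A$ for the linearized flow $A$. In types $ADE$ this computes the quantum double ramification hierarchy of the Dubrovin--Saito cohomological field theory, extending the $D_4$ result of du Crest de Villeneuve and Rossi. In types $BCFG$ the formula has a pole in the dispersion parameter, and this is unavoidable: the principal hierarchy of a finite irreducible Coxeter group can be quantized if and only if the group is of type $ADE$.
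\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The double ramification (DR) hierarchy \cite{Bur15} is a system of commuting Hamiltonians attached to a cohomological field theory (CohFT), and Buryak and Rossi \cite{BR16} showed that it has a natural quantization. A recursion produces the whole quantum hierarchy from one Hamiltonian $\oG_{1,1}$. The classical part $\og_{1,1}$ of this Hamiltonian only involves curves of compact type. The quantum correction involves the full DR cycle, and is harder to compute.

For the Dubrovin--Saito CohFT of a simple singularity, $\oG_{1,1}$ was found in type $A_1$ in \cite{BR16} and in types $A_2,A_3$ in \cite{BDGR20}, where the genus one correction is also given for any CohFT. Du Crest de Villeneuve and Rossi \cite{dCR19} treated $D_4$ by solving for the coefficients of a general ansatz. They matched the classical limit with the $D_4$ Drinfeld--Sokolov hierarchy \cite{DS84}, and so quantized the latter explicitly. By folding they also obtained the classical $B_3$ and $G_2$ hierarchies. These come from partial CohFTs \cite{LRZ15}, to which the quantization of \cite{BR16} does not apply.

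The classical side is now understood in all types. Blot, Lewa\'nski and Shadrin \cite{BLS24} proved the equivalence of the DR and Dubrovin--Zhang hierarchies, and this equivalence respects the bihamiltonian structures \cite{BR24} and folding \cite{LZZ26}. Thus a quantization is known to exist in types $ADE$. To our knowledge, the literature contains no general formula for it, no uniqueness statement, and no analogue in the other types.

In this paper we settle these three questions (Theorem \ref{thm:main}). For every simple Lie algebra the Drinfeld--Sokolov hierarchy has an essentially unique homogeneous quantization, which is generated through the DR recursion by
\[
\oG_{1,1}=\og_{1,1}-i\hbar\,\Delta\og_{1,1}+\frac{i\hbar}{2(h+1)}\Tr (A\log A).
\]
Here $h$ is the Coxeter number, $\Delta$ is an explicit second order operator with constant coefficients, and $A$ is the linearization of the flow of $\og_{1,1}$. The trace, made precise in \eqref{eq:T}, is a local form of the zero-point energy. In types $ADE$ the formula gives exactly the quantum DR Hamiltonian. It therefore expresses the integrals of the CohFT against $\lambda_{g-1}\mathrm{DR}_g$ through those against $\lambda_g\mathrm{DR}_g$, in all genera. The classical Hamiltonian $\og_{1,1}$ is our input, and we give no new formula for it.

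In types $BCFG$ the formula contains a nonzero term of order $\hbar/\eps^2$, where $\eps$ is the dispersion parameter. We show that these hierarchies have no quantization by power series in $\eps$ and $\hbar$, even to first order in $\hbar$ and without homogeneity (Theorem \ref{thm:nogo}). The obstruction is the logarithmic singularity of the $G$-function found by Hertling \cite{Her02} and Strachan \cite{Str03}.

Several known ideas enter the proofs. The first correction to the commutator is the logarithmic cocycle of \cite{KK91,Rad91}, and our main step is to trivialize it with the logarithm of the recursion operator. Lemma \ref{lem:second} is a variant of a result of Yang \cite{Yan20}. Existence to all orders in types $BCFG$ is deduced from the theorem of Feigin and Frenkel \cite{FF96}, who quantized the \emph{second} Poisson structure. For vertex algebras in the context of quantum DR hierarchies see also \cite{Wan24}.

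\section{Classical Drinfeld--Sokolov hierarchies}

\subsection{Double ramification coordinates}\label{sec:setup}
Let $\gfr$ be a simple Lie algebra with rank $N$, Coxeter number $h$ and exponents $m_\alpha$, where $m_1=1$. The orbit space $M$ of its Weyl group is a Frobenius manifold \cite{Dub99}. It has flat coordinates $u^\alpha$ of degrees $w_\alpha=h+1-m_\alpha$, flat fields $e_\alpha$, metric $\eta$, product $\circ$, Euler field $E$ and unit $e=e_1$. We write $\d_e=\d/\d u^1$.

Let $\cA=\mbC[u^\alpha_s]_{s\ge0}$, with $\d=\d_x$ and $u^\alpha_s=\d^su^\alpha$, and let $\Lambda=\cA/(\d\cA\oplus\mbC)$. The class of $f$ is $\of=\int f\,dx$. We use the \emph{differential degree} $\deg u^\alpha_s=s$, with homogeneous components $f^{[k]}$, and the \emph{weight} $\wt u^\alpha_s=w_\alpha+s$. The Poisson bracket is given by the operator $\eta^{\alpha\beta}\d$. The flow of $\of$ is $X_f=\{\cdot,\of\}$, and its linearization is $A_f=\eta\,\d\Hess\of$, where $\eta=(\eta^{\alpha\beta})$ and $\Hess\of$ is the self-adjoint operator linearizing $\delta\of/\delta u$. We have
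\begin{equation}\label{eq:var}
\frac{\delta}{\delta u^\alpha}\{\of,\og\}=X_g\frac{\delta\of}{\delta u^\alpha}-X_f\frac{\delta\og}{\delta u^\alpha}.
\end{equation}

Let $g_j$, for $j=(\alpha,p)$ and $p\ge-1$, be the DR densities at $\eps=1$ of the Dubrovin--Saito CohFT of $\gfr$. If $\gfr$ is not simply laced we take the invariant sector of the corresponding $ADE$ theory \cite{LRZ15}. We write $X_j,A_j$ for $X_{g_j},A_{g_j}$, and $\cH$ for the span of the $\og_j$. We will use the following known facts.

\begin{itemize}
\item[(H1)] The $\og_j$ commute and are linearly independent. The density $g_{\alpha,p}$ has weight $(p+1)h+m_\alpha+1$ and only has components of even differential degree. Moreover $g_{\alpha,-1}=\eta_{\alpha\mu}u^\mu$ (these give the Casimirs), $\d_eg_{\alpha,p+1}=g_{\alpha,p}$, and
\[
\og_{1,0}=\int\tfrac12\eta_{\mu\nu}u^\mu u^\nu dx,\qquad \frac{\delta\og_{1,1}}{\delta u^1}\in\tfrac12\eta_{\mu\nu}u^\mu u^\nu+\d^2\cA .
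\]
\item[(H2)] The $\og^{[0]}_j$ form the principal hierarchy of $M$. Thus $\eta\Hess\og_j^{[0]}=v_j\circ{}$ for vector fields $v_j$ with $v_{\alpha,0}=e_\alpha$ and $\d_ev_{\alpha,p+1}=v_{\alpha,p}$. In particular, along any line parallel to $e$, linear combinations of the $v_j$ realize all finite jets.
\item[(H3)] A weight-preserving Miura transformation identifies $\cH$ and $\eta\d$ with the space of Hamiltonians and the first Poisson structure of the Drinfeld--Sokolov hierarchy of $\gfr$. The second structure becomes a differential operator $K$, preserved by all the flows, with
\[
\d_eK=\eta\d,\qquad K\frac{\delta\og_{\alpha,p-1}}{\delta u}=\Big(p+\frac{m_\alpha}h\Big)\eta\d\,\frac{\delta\og_{\alpha,p}}{\delta u}.
\]
\end{itemize}
For (H1) and (H2) see \cite{Bur15,BDGR18,BDGR20}. Fact (H3) combines \cite{BLS24,BR24,LZZ26} with the identification of the Dubrovin--Zhang and Drinfeld--Sokolov hierarchies \cite{GM05,FGM10,DLZ08,LRZ15}.

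\subsection{The recursion operator}
Give $\d$ weight $1$. Let $\cP_d$ be the space of $N\times N$ pseudo-differential operators over $\cA$ whose $(\alpha,\beta)$ entry has weight $d+w_\alpha-w_\beta$. Conjugation by $\mathrm{diag}(\d^{w_\alpha})$ gives all entries weight $d$, and \emph{orders and expansions will always refer to this conjugated form}. Since all $w_\alpha\ge2$, any $Y\in\cP_d$ equals $Y|_0+O(\d^{d-2})$, where the value $Y|_0$ at $u=0$ is a constant matrix times $\d^d$. We call $Y$ \emph{reduced} if $Y|_0=0$.

Put $R=K(\eta\d)^{-1}\in\cP_h$, and note that $A_{\alpha,p}\in\cP_{ph+m_\alpha}$ and $A_{1,0}=\d$. The flows commute and preserve both Poisson structures, so
\begin{equation}\label{eq:flat}
X_jA_k-X_kA_j=[A_j,A_k],\qquad X_jR=[A_j,R].
\end{equation}

\begin{lemma}\label{lem:C}
We have $R|_0=C\d^h$ with $C$ invertible and diagonalizable. For $p\ge0$, the operator $A_{\alpha,p+1}|_0$ is a nonzero multiple of $(RA_{\alpha,p})|_0$.
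\end{lemma}
\begin{proof}
The second claim is the linearization of (H3) at $u=0$. By the definition of the Drinfeld--Sokolov reduction, the kernel of $K$ at a Lax operator $\mathcal L$ is the space of $\gfr$-valued solutions $y$ of $[\mathcal L,y]=0$. At the constant loop $u=\lambda e$ we have $K=(R|_0+\lambda)\eta\d$ and $\mathcal L=\d+\xi_\lambda$. Here the cyclic element $\xi_\lambda$ is conjugate to $\lambda^{1/h}\xi_1$ for $\lambda\ne0$ and any choice of the root, and $\xi_1$ is regular semisimple \cite{Kos59}. Taking solutions proportional to $e^x$, we see that $\dim\ker(C+\lambda)$ is the multiplicity of the eigenvalue $-\lambda^{-1/h}$ of $\ad\xi_1$. Since $\gfr$ has $Nh$ roots, these dimensions add up to $N$ over $\lambda\ne0$.
\end{proof}

\subsection{Conserved functionals}
A functional of polynomial degree $n$ in the $u^\alpha_s$ is determined by its \emph{symbol}. This is the $S_n$-equivariant polynomial map from the hyperplane $a_1+\dots+a_n=0$ to $n$-linear forms on $\mbC^N$ obtained by polarizing on the exponentials $e^{a_sx}$.

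\begin{lemma}\label{lem:cons}
If $\of\in\Lambda$ commutes with $\og_{1,1}$ and all $\og_{\alpha,0}$, then $\of\in\cH$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:C}, the linear part of $X_{1,1}$ acts on symbols with eigenvalues $\sum_s c_sa_s^{h+1}$, where all $c_s\ne0$. For $n\ge3$ these do not vanish identically on the hyperplane. Hence a functional that commutes with $\og_{1,1}$ and has no terms of polynomial degree $\le2$ is zero. Now $A_f|_0$ commutes with $A_{1,1}|_0$ and the $A_{\alpha,0}|_0$, hence with every $A_j|_0$. So $\{\of,\og_j\}$ has no terms of degree $\le2$. It commutes with $\og_{1,1}$, and therefore vanishes.

The component $\of_0$ of lowest differential degree then commutes with all $\og_j^{[0]}$. Let $z=\eta\,\delta\of_0/\delta u$, with linearization $\ell$. By \eqref{eq:var}, the differential operator $v\mapsto\ell(u_x\circ v)-z_x\circ v$ kills every $v_j$. By (H2) the $x$-jets of the $v_j$, to any given order, span all jets at a generic point, so this operator is zero. As $u_x\circ$ is generically invertible, $\ell$ has order zero. Thus $z$ and $f_0$ depend on $u$ only, and $\d z/\d u^\beta=e_\beta\circ\d_ez$.

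This equation is preserved by $\d_e$, and its solutions with $\d_ef_0=0$ are affine. By (H1) and induction on the degree in $u^1$, the functional $\of_0$ is a combination of the $\og_j^{[0]}$. Subtract the same combination of the $\og_j$ from $\of$. The remainder has no component of differential degree zero, so by the above it vanishes.
\end{proof}

\section{The first quantum correction}

\subsection{The quantum commutator}
Set $\nu=-i\hbar$. For an even function $P(z)$ let
\[
\mathsf C_P=\sum_{s,l\ge0}\eta^{\alpha\beta}\,\d_x^s\d_y^lP(x-y)\,\frac{\d}{\d u^\alpha_s(x)}\frac{\d}{\d u^\beta_l(y)} .
\]
The propagator of the star product of \cite{BR16} is $\hbar\sum_{k>0}ike^{ikz}=\nu/(4\sin^2\frac z2)$, for $\operatorname{Im}z>0$. Reversing the order of the factors gives the other boundary value. Hence the commutator used in \cite{BR16,BDGR20,dCR19} is
\begin{equation}\label{eq:comm}
\frac1\hbar[f,\og]=\frac1\nu\Res_{y=x}e^{\nu\mathsf C_P}f(x)g(y),\qquad P(z)=\frac1{4\sin^2(z/2)},
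\end{equation}
where functions of $y$ are expanded at $x$.

\begin{definition}\label{def:quant}
A \emph{homogeneous quantization} of the hierarchy is a commuting family $\oG_j\in\Lambda[\hbar]$ such that $\oG_j|_{\hbar=0}=\og_j$ and all terms in the coefficient of $\hbar^n$ have weight at most $\wt g_j-nh$.
\end{definition}

To restore $\eps$, set $|u^\alpha_s|=w_\alpha$, $|\eps|=1$, $|\hbar|=h+2$, and multiply each monomial by the power of $\eps$ that makes $|\oG_j|=\wt g_j$. With $\deg\eps=-1$ and $\deg\hbar=-2$, the bound on weights becomes $\deg\oG_j\le0$. These are the two degree conditions satisfied by quantum DR hierarchies \cite[Section 3.1]{dCR19}, except that we allow negative powers of $\eps$.

Let $[f,\og]_0$ be the right-hand side of \eqref{eq:comm} with $P(z)=z^{-2}$. Thus $\nu[f,\og]_0$ is the product $g_{(0)}f$ in the Heisenberg vertex algebra, and $[\cdot,\cdot]_0$ is homogeneous if $\wt\nu=h$. Define
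\begin{gather}
\rho(z)=\frac1{4\sin^2(z/2)}-\frac1{z^2}=\frac1{12}+\frac{z^2}{240}+\frac{z^4}{6048}+\cdots,\notag\\
\Delta=\frac12\sum_{s,l\ge0}(-1)^l\rho^{(s+l)}(0)\,\eta^{\alpha\beta}\frac{\d^2}{\d u^\alpha_s\d u^\beta_l}.\label{eq:Delta}
\end{gather}
The operator $\Delta$ commutes with $\d$ and lowers weights by at least $h+2$. By Taylor's formula it acts on $f(x)g(y)$ as $\Delta\otimes1+1\otimes\Delta+\mathsf C_\rho$. This gives the usual change of Wick ordering,
\begin{equation}\label{eq:wick}
\tfrac1\hbar[e^{\nu\Delta}f,e^{\nu\Delta}\og]=e^{\nu\Delta}[f,\og]_0 .
\end{equation}

Let $\Tr Y=\int\tr\operatorname{res}Y\,dx$ be the Adler trace. The derivation $\ad\log\d$ is defined by
\[
[\log\d,b\,\d^n]=\sum_{k\ge1}\frac{(-1)^{k-1}}k\,b^{(k)}\d^{n-k},
\]
and $\Tr[\log\d,Y]=0$. Both are compatible with conjugation by constant coefficient operators.

\begin{lemma}
We have $[\of,\og]_0=\{\of,\og\}-\frac\nu2\Tr\big(A_f[\log\d,A_g]\big)+O(\nu^2)$.
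\end{lemma}
\begin{proof}
The map $\int dx\Res_{y=x}$ kills derivatives in $x$ and in $y$. Integrating by parts in both variables, the term with two contractions becomes
\[
\frac\nu2\int\Res_{y=x}\tr\Big(\Hess\of\,\eta\,\d_x\frac1{x-y}\Big)\Big(\Hess\og\,\eta\,\d_y\frac1{y-x}\Big)dx .
\]
The two operators here are the conjugates of $A_f$ and $A_g$ by $\eta\d$. For scalar operators,
\[
\Res_{y=x}\Big(a(x)\d_x^m\frac1{x-y}\Big)\Big(b(y)\d_y^n\frac1{y-x}\Big)=\frac{(-1)^{n+1}m!\,n!}{(m+n+1)!}\,a\,b^{(m+n+1)} .
\]
This is the opposite of $\operatorname{res}\big(a\d^m[\log\d,b\d^n]\big)=\frac d{ds}\binom{m+s}{m+n+1}\big|_{s=0}\,a\,b^{(m+n+1)}$.
\end{proof}

Therefore the functionals $e^{\nu\Delta}(\og_j+\nu Q_j)$ commute modulo $\hbar^3$ exactly when
\begin{equation}\tag{E$_\vartheta$}
X_kQ_j-X_jQ_k=\frac\vartheta2\Tr\big(A_j[\log\d,A_k]\big)\qquad\text{for all }j,k
\end{equation}
holds with $\vartheta=1$. The difference of two solutions solves (E$_0$). Adding elements of $\cH$ to the $Q_j$ preserves either equation.

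\subsection{Logarithms of matrix operators}

\begin{lemma}\label{lem:log}
Let $S\in\cP_n$, $n\ge1$, satisfy $S|_0=C_S\d^n$ with $C_S$ invertible and diagonalizable.
\begin{itemize}
\item[(a)] If $Y\in\cP_d$ is reduced and nonzero, then $\ord[S,Y]\ge n-1+\ord Y$.
\item[(b)] There is a unique reduced $\Theta_S\in\cP_0$ with $[\log\d+\Theta_S,S]=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Split matrices into blocks according to the eigenvalues $c_a$ of $C_S$. Since $\ad C_S$ is invertible on off-diagonal blocks, we can remove these from $S$ order by order. This gives $\Psi\in\cP_0$ with $\Psi|_0=1$ such that $S'=\Psi^{-1}S\Psi$ is block diagonal.

For (a) we may replace $S$ by $S'$ and treat each block of $Y$ separately. If the block $(a,b)$ has leading term $y\,\d^k$, the same block of $[S',Y]$ has leading term $(c_a-c_b)y\,\d^{n+k}$ for $a\ne b$, and $nc_ay_x\d^{n+k-1}$ for $a=b$. Here $y_x\ne0$ because $Y$ is reduced.

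Uniqueness in (b) follows from (a). The operator $S''=C_S^{-1}S'$ is monic, so the coefficients of $\Xi(s)=(S'')^s\d^{-ns}$ are polynomials in $s\in\mathbb N$. Differentiate the identity $\Xi(s)\,\d^{ns}S''\d^{-ns}=S''\,\Xi(s)$ at $s=0$. It shows that $\log\d+\frac1n\Xi'(0)$ commutes with $S''$, and so with $S'$, being block diagonal. Then $\Theta_S=\frac1n\Psi\,\Xi'(0)\Psi^{-1}+\Psi[\log\d,\Psi^{-1}]$.
\end{proof}

So $n\Theta_S$ is $\log S$ with the logarithm of the leading term discarded, and the proof computes any of its coefficients in finitely many steps. By Lemma \ref{lem:C} this applies to $R$ and to $A:=A_{1,1}$. We define
\begin{equation}\label{eq:T}
T=\Tr(A\,\Theta_A)-c\,\og_{1,0},
\end{equation}
where the constant $c$ is chosen so that $T$ does not involve $u^1$. This is possible: $T$ has weight $h+2$, and the only monomial of that weight containing some $u^1_s$, apart from a total derivative, is $u^1g_{1,-1}$. Note that $T$ is computed from $\og_{1,1}$ alone. The symmetry $x\mapsto-x$ sends $A$ to $-A$ and fixes $\Theta_A$, so $T$ only has components of even differential degree.

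\subsection{The trace formula}

\begin{proposition}\label{prop:trace}
The functionals $Q_j=-\frac12\Tr(A_j\Theta_R)$ have weight $\wt g_j-h$ and solve \textup{(E$_1$)}. Moreover $Q_{1,1}+\frac12T$ is a multiple of $\og_{1,0}$.
\end{proposition}
\begin{proof}
Write $\Theta=\Theta_R$ and $L=\log\d+\Theta$. The derivations $X_j-\ad A_j$ and $\ad L$ kill $R$, hence so does their commutator. Thus the reduced operator $X_j\Theta-[A_j,L]$ commutes with $R$, and Lemma \ref{lem:log}(a) gives $X_j\Theta=[A_j,L]$.

Consider the skew forms $\omega_\d(Y,Y')=\Tr(Y[\log\d,Y'])$ and $\omega_L(Y,Y')=\Tr(Y[L,Y'])$. They are related by $\omega_L(Y,Y')=\omega_\d(Y,Y')-\Tr([Y,Y']\Theta)$. Using \eqref{eq:flat} we get
\begin{align*}
X_k\Tr(A_j\Theta)-X_j\Tr(A_k\Theta)&=-\Tr([A_j,A_k]\Theta)-2\omega_L(A_j,A_k)\\
&=-\omega_\d(A_j,A_k)-\omega_L(A_j,A_k).
\end{align*}
So (E$_1$) will follow once we show that $\omega_L(A_j,A_k)=0$.

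Let $j=(\alpha,p)$ with $p\ge0$. By Lemma \ref{lem:C} there is a multiple $Y_n$ of $R^{-n}A_{\alpha,p+n}$ with $Y_n|_0=A_j|_0$, and we take $Y_0=A_j$. By \eqref{eq:flat} we have $\ord[R,Y_n]\le h-2-nh$, so $\ord(Y_n-Y_{n+1})\le-1-nh$ by Lemma \ref{lem:log}(a). Hence $Y_n$ converges to an operator $Z_j$ commuting with $R$, and $A_j^-=A_j-Z_j$ is reduced of order $\le-1$. The operators $[L,Z_j]$ and $X_kZ_j-[A_k,Z_j]$ are reduced and commute with $R$, so both vanish. The first vanishing gives $\omega_L(A_j,A_k)=\omega_L(A_j^-,A_k^-)$, which is the trace of an operator of order $\le-3$, hence zero. The second shows that $\Tr Z_j$ is conserved by all the flows.

Now let $j=(1,1)$, $A|_0=C'\d^{h+1}$, $A^-=a\,\d^{-1}+\cdots$ and $Y=\Theta_A-\Theta$. Then
\[
[A,Y]=[L,A^-]=a_x\d^{-2}+O(\d^{-3}),
\]
so $Y=y\,\d^{-h-2}+\cdots$ by Lemma \ref{lem:log}(a). The matrix trace of the coefficient of $\d^{-2}$ gives $(h+1)\tr(C'y_x)=\tr a_x$. As $y$ and $a$ vanish at $u=0$, we get $(h+1)\tr(C'y)=\tr a$. Since $\Tr A=0$, this means $(h+1)\Tr(AY)=\Tr A^-=-\Tr Z_{1,1}$. By Lemma \ref{lem:cons} this conserved functional of weight $h+2$ is a multiple of $\og_{1,0}$.
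\end{proof}

We call a solution of (E$_\vartheta$) \emph{normalized} if $Q_{1,1}$ and the $Q_{\alpha,0}$ have no linear terms and do not involve $u^1$ or its derivatives. If $\wt Q_j\le\wt g_j-h$, then $\wt Q_{\alpha,0}\le h$ and $\wt Q_{1,1}\le h+2$, so we can normalize by subtracting Casimirs and a multiple of $\og_{1,0}$. In particular (E$_1$) has a normalized solution with $Q_{1,1}=-\frac12T$.

\section{The obstruction along the caustic and rigidity}

\subsection{The caustic and the $G$-function}
Until Section \ref{sec:rigid}, $M$ is the orbit space of any finite irreducible Coxeter group, with weights as in Section \ref{sec:setup}. The $\og_j$ are either the Hamiltonians of its principal hierarchy or, for a Weyl group, the Drinfeld--Sokolov Hamiltonians. At semisimple points let $r^a$ be the eigenvalues of $E\circ$, and let $\pi_a=\d/\d r^a$ be the idempotents.

The \emph{caustic} is the non-semisimple locus. We use the following description from \cite{Her02} and \cite[Theorem 3, Table 1]{Str03}. Off a subset of codimension two in $M$, each point of the caustic has local coordinates $t,\kappa,r^3,\dots,r^N$ in which $\d_t,\d_{r^3},\dots,\d_{r^N}$ are orthogonal idempotents and
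\[
\d_t\circ\d_\kappa=\d_\kappa,\qquad\d_\kappa\circ\d_\kappa=\kappa^{m-2}\d_t,\qquad m\ge3 .
\]
We call these \emph{points of type $m$}. Points of type $m\ge4$ exist if and only if the group is not of type $ADE$. Near a point of type $m$ the $G$-function satisfies
\begin{equation}\label{eq:G}
d\mathsf G=\gamma\,\frac{d\kappa}\kappa+\text{holomorphic},\qquad\gamma=-\frac{(m-2)(m-3)}{24m}.
\end{equation}

At a semisimple point there is a homogeneous CohFT with genus zero part $M$ and genus one potential $\mathsf G$ \cite{Giv01,Tel12}. In its quantum DR Hamiltonians at $\eps=0$, take the two-derivative part of the coefficient of $\nu$. By \cite[Theorem 3.1]{BDGR20} this part is given by a universal formula, which is linear in the classical density and otherwise involves only the structure constants and $d\mathsf G$. We thus get functionals $Q_j^{\mathrm{ss}}$, defined on the whole semisimple locus, which solve (E$_1$) for the principal hierarchy. For $j=(\alpha,0)$ the formula reads
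\begin{equation}\label{eq:ss}
Q^{\mathrm{ss}}_{\alpha,0}=-\int\frac{\d}{\d u^\alpha}\Big(\frac1{48}c^\mu_{\mu\beta\sigma}+\frac12c^\mu_{\beta\sigma}\frac{\d\mathsf G}{\d u^\mu}\Big)u^\beta_xu^\sigma_x\,dx,
\end{equation}
where the $c$'s are the third and fourth derivatives of the Frobenius potential.

\subsection{The deformed product}
Fix a normalized solution $Q_j\in\Lambda$ of (E$_\vartheta$), and work over $\mbC[\tau]/(\tau^2)$. The right-hand side of (E$_\vartheta$) has differential degree at least three. Hence the functions $f_j=g_j^{[0]}+\tau Q_j^{[0]}$ give commuting functionals, which means that the matrices $V_j=\eta\Hess f_j$ commute. By normalization $V_{\alpha,0}e=e_\alpha$. So
\[
e_\alpha\circ_\tau e_\beta:=V_{\alpha,0}e_\beta=V_{\alpha,0}V_{\beta,0}e
\]
is a commutative associative product, given by the third derivatives of a potential. Also $V_j=v_j\circ_\tau{}$, where now $v_j=V_je$.

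As on any Frobenius manifold, the Hertling--Manin identity implies that idempotent vector fields commute and preserve the product \cite{Her02}. This argument is algebraic, and holds over $\mbC[\tau]/(\tau^2)$. At semisimple points the characters of $\circ_\tau$ are therefore closed forms $dr^a+\tau\omega^a$.

In the next lemma and proposition, $r^a$ and $\pi_a$ refer to $\circ_\tau$, and $v^a=dr^a(v)$. The flow of $f_j$ sends $r^a$ to $v_j^ar^a_x$. Commutativity of these flows gives $\pi_bv_j^a=\Gamma_{ab}(v_j^b-v_j^a)$ for $b\ne a$, with $\Gamma_{ab}$ independent of $j$. Define quadratic forms $B_j$ on the semisimple locus by
\[
\int B_j(u_x,u_x)\,dx=\og_j^{[2]}+\tau\big(Q_j^{[2]}-\vartheta Q_j^{\mathrm{ss}}\big).
\]
The degree three parts of $\{\og_j,\og_k\}=0$ and of (E$_\vartheta$) say that $\{\int B_j(u_x,u_x)dx,\of_k\}$ is symmetric in $j$ and $k$.

\begin{lemma}[cf.\ \cite{Yan20}]\label{lem:second}
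We have $B_j(\pi_a,\pi_a)=\chi_a\,\pi_av_j^a$, where $\chi_a$ is holomorphic, independent of $j$, and locally a function of $r^a$ alone.
\end{lemma}
\begin{proof}
Let $(v,B)$ and $(w,B')$ be linear combinations of the pairs $(v_j,B_j)$. By (H2), the values of all $v^a$ and $\pi_av^a$ at a given point can be prescribed freely. The derivative of $\int\sum B_{ab}r^a_xr^b_x\,dx$ along the flow of $w$ has density
\[
\sum_{a,b}B_{ab}(w^a-w^b)r^a_{xx}r^b_x+\sum_{a,b,l}\Big(\big(w^l-\tfrac{w^a+w^b}2\big)\pi_lB_{ab}+B_{ab}\,\pi_l\tfrac{w^a+w^b}2\Big)r^a_xr^b_xr^l_x .
\]
A density of this shape, with a skew coefficient in the first sum, is a total derivative only if it is zero. So the expression is symmetric under $(v,B)\leftrightarrow(w,B')$. The first sum then gives $B_{ab}=s_{ab}(v^a-v^b)$ for $a\ne b$, and the coefficient of $(r^a_x)^3$ gives $B_{aa}=\chi_a\pi_av^a$. Here $s_{ab}$ and $\chi_a$ are holomorphic and independent of $(v,B)$.

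Fix a point and $b\ne a$. Choose $v$ vanishing there with $\pi_av^a=1$, and $w$ with $w^a-w^b=1$. At that point $\pi_b\pi_av^a=\pi_bw^a=-\Gamma_{ab}$. The coefficient of $(r^a_x)^2r^b_x$ is then $s_{ab}-\pi_b\chi_a$, and after the exchange it is $s_{ab}$. Hence $\pi_b\chi_a=0$.
\end{proof}

Modulo $\tau$, the function $\chi_a$ depends only on the $\og_j$ and has weight zero. Being a function of $r^a$, it is locally a constant $c_a$.

Next we put $\circ_\tau$ in normal form near a point of type $m$. The idempotents $\d_t,\d_{r^3},\dots,\d_{r^N}$ lift to holomorphic commuting fields preserving $\circ_\tau$. A holomorphic change of coordinates, trivial modulo $\tau$, makes the lifts coordinate fields again. The rank two factor contains a unique field $\zeta\equiv\d_\kappa$ mod $\tau$ with $d\kappa(\zeta)=1$ and $\zeta\circ_\tau\zeta$ proportional to $\d_t$. By uniqueness its coefficients depend on $\kappa$ only. After shifting $t,r^3,\dots,r^N$ by functions of $\kappa$ we have $\zeta=\d_\kappa$, and
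\begin{equation}\label{eq:y}
\d_\kappa\circ_\tau\d_\kappa=y^2\d_t,\qquad y^2=\kappa^{m-2}+\tau a(\kappa),\qquad y=\kappa^{(m-2)/2}+\tau y_1(\kappa),
\end{equation}
with $a$ holomorphic. If $\circ_\tau=\circ$, we make no change of coordinates and $y_1=0$. Up to differentials of bounded functions coming from the change of coordinates, $\omega^1=-\omega^2=y_1d\kappa$ and $\omega^a=0$ for $a\ge3$.

\subsection{The anomaly}

\begin{proposition}\label{prop:local}
Near a point of type $m\ge4$, as $\kappa\to0$,
\begin{equation}\label{eq:local}
(c_1-c_2)\big(y_1'+O(y_1)\big)=\vartheta\big(-\gamma\kappa^{-2}+O(\kappa^{-1})\big)+O(1).
\end{equation}
In particular, if $\vartheta=1$, then $c_1\ne c_2$ and $\circ_\tau\ne\circ$.
\end{proposition}
\begin{proof}
Choose $v=e_\alpha$ whose component $v^\kappa$ does not vanish at the point, and let $B=B_{\alpha,0}$. The $\mathsf G$-term in \eqref{eq:ss} comes from the Lie derivative along $v$ of the form $d\mathsf G(\cdot\circ\cdot)$. So \eqref{eq:G} gives
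\[
2B(\d_t,\d_\kappa)=\text{holomorphic}+\tau\vartheta\big(-\gamma v^\kappa\kappa^{-2}+O(\kappa^{-1})\big).
\]
On the other hand $\pi_{1,2}=\frac12(\d_t\pm y^{-1}\d_\kappa)$ and $v^{1,2}=v^t\pm yv^\kappa$. By Lemma \ref{lem:second},
\begin{align*}
2B(\d_t,\d_\kappa)&=2y\big(B(\pi_1,\pi_1)-B(\pi_2,\pi_2)\big)\\
&=(\chi_1+\chi_2)\big(\d_\kappa v^t+y^2\d_tv^\kappa\big)+(\chi_1-\chi_2)\big(y\,\d_tv^t+\d_\kappa(yv^\kappa)\big).
\end{align*}
The coefficient of $\tau$ in $\chi_{1,2}$ is locally a function of $t\pm\frac2m\kappa^{m/2}$. Along a level set of this function we can move to a fixed compact set away from the caustic, so this coefficient is bounded. Also $\kappa^{(m-2)/2}$ and its derivative are bounded, because $m\ge4$. Comparing coefficients of $\tau$ and dividing by $v^\kappa$ gives \eqref{eq:local}. The last claim follows since $\gamma\ne0$.
\end{proof}

\begin{theorem}\label{thm:nogo}
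For a finite irreducible Coxeter group the following are equivalent.
\begin{itemize}
\item[(i)] The group is of type $ADE$.
\item[(ii)] There are commuting functionals $\oG_j$ with densities in $\mbC[[u^*]][u^*_{>0}][[\eps,\hbar]]$ which reduce to the principal hierarchy at $\eps=\hbar=0$.
\item[(iii)] There are functionals as in \textup{(ii)} that are only required to commute modulo $\hbar^3$.
\end{itemize}
\end{theorem}
\begin{proof}
The quantum DR hierarchy \cite{BR16} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is trivial. Assume (iii) and set $\eps=0$. The coefficients of $\nu$ in $e^{-\nu\Delta}\oG_j$ solve (E$_1$) for the principal hierarchy. That equation is homogeneous for both gradations. So the components $Q_j$ of differential degree two and weight $\wt g_j-h$ solve it too. They are polynomial and normalized, and $\circ_\tau=\circ$. By Proposition \ref{prop:local} there is no point of type $m\ge4$.
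\end{proof}

\subsection{Rigidity}\label{sec:rigid}
We return to the Drinfeld--Sokolov hierarchy of $\gfr$. Suppose that $P_\alpha$ and $P$ do not involve $u^1$ and satisfy (E$_0$) for the \emph{principal} flows with indices $(\alpha,0)$ and $(1,1)$. Applying $\delta/\delta u^1$ and using \eqref{eq:var} and (H1), we find
\begin{equation}\label{eq:P}
\d\frac{\delta P_\alpha}{\delta u^\beta}=\d\frac{\delta P_\beta}{\delta u^\alpha},\qquad
\d\frac{\delta P}{\delta u^\alpha}=u^\mu\,\d\frac{\delta P_\alpha}{\delta u^\mu}.
\end{equation}

\begin{theorem}\label{thm:rigid}
If $Q_j\in\Lambda$ solve \textup{(E$_0$)} and all terms of $Q_j$ have weight at most $\wt g_j-h$, then $Q_j\in\cH$ for all $j$.
\end{theorem}
\begin{proof}
We may assume that the solution is normalized and that $\wt Q_j=\wt g_j-s$ for a single $s\ge h$. By Lemma \ref{lem:cons} it suffices to show that $Q_{1,1}$ and all $Q_{\alpha,0}$ vanish.

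\emph{Step 1: terms without derivatives.} The forms $\omega^a$ have bounded primitives near every point of type $m$. For $m=3$ this holds because $y_1=O(\kappa^{-1/2})$. For $m\ge4$, Proposition \ref{prop:local} applied to the solution of (E$_1$) from Proposition \ref{prop:trace} shows that $c_1\ne c_2$. These constants depend only on the $\og_j$. So \eqref{eq:local} with $\vartheta=0$ shows that $y_1$ is bounded for our solution.

For a reflection hyperplane $\Pi$ consider the finite map
\[
\varphi\colon\mbC\times\Pi\to M,\qquad(\lambda,z)\mapsto[z]+\lambda e .
\]
The hypersurface $\det(E\circ)=0$ is the image of the reflection hyperplanes \cite{Dub99}. Hence $\lambda$ is one of the $r^a$ at $\varphi(\lambda,z)$, and every branch $r^a$ arises in this way from some $\Pi$. Where the $r^a$ are distinct, pull back the form $\omega^a$ of the branch $r^a=\lambda$. This defines a single-valued holomorphic form $\omega$, which extends over the preimage of the semisimple locus. Near a generic point of the preimage of the caustic, $\omega$ has a bounded primitive with at most two branches. Its monodromy is an additive constant, hence zero, so $\omega$ extends there by Riemann's theorem. By Hartogs' theorem it extends to $\mbC\times\Pi$.

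The coordinates $\lambda,z$ have positive weights, while $\omega$ has weight $h-s\le0$. So $\omega=0$. Thus $\circ_\tau=\circ$, that is, $Q_{\alpha,0}^{[0]}=0$. The second equation in \eqref{eq:P} now gives $Q_{1,1}^{[0]}=0$.

\emph{Step 2: terms with derivatives.} Suppose that $k>0$ is the lowest differential degree occurring in $Q_{1,1}$ and the $Q_{\alpha,0}$. Then $P=Q_{1,1}^{[k]}$ and $P_\alpha=Q^{[k]}_{\alpha,0}$ satisfy \eqref{eq:P}. For fixed $a_1,\dots,a_n$, view the degree $n$ symbol of $v_0^\alpha P_\alpha$ as a multilinear form in vectors $v_0,\dots,v_n$. By the first equation in \eqref{eq:P} it is invariant under each transposition $v_0\leftrightarrow v_l$, so it is totally symmetric. By polarization, it suffices to show that for each $v\in\mbC^N$ the restriction $q$ of $v^\alpha P_\alpha$ to the loops $u=\phi(x)v$ vanishes.

Let $p$ be the restriction of $P$. The second equation in \eqref{eq:P} gives $\d(\delta p/\delta\phi)=\phi\,\d(\delta q/\delta\phi)$, whose linearization is
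\[
\d\Hess p=\phi\,\d\Hess q+(\delta q/\delta\phi)_x .
\]
Suppose that $\Hess q$ has order $n>0$ and leading coefficient $b$. Then $\Hess p$ has leading coefficient $\phi b$. By self-adjointness their next coefficients are $\frac n2b_x$ and $\frac n2(\phi b)_x$. The coefficient of $\d^n$ gives $(1+\frac n2)\phi_xb=0$, which is absurd. So $\delta q/\delta\phi$ depends on $\phi$ only, and $q=0$ because $k>0$. Hence $P_\alpha=0$, and then $P=0$ by \eqref{eq:P}. This contradicts the choice of $k$.
\end{proof}

\section{Quantum Drinfeld--Sokolov hierarchies}

\subsection{The main theorem}
Let $D=\sum u^\alpha_s\frac\d{\d u^\alpha_s}+\eps\frac\d{\d\eps}+2\hbar\frac\d{\d\hbar}$. It commutes with $\hbar\Delta$.

\begin{theorem}\label{thm:main}
Let $\gfr$ be any simple Lie algebra.
\begin{itemize}
\item[(a)] The Drinfeld--Sokolov hierarchy of $\gfr$ has a homogeneous quantization. Any two differ by a substitution $\oG_j\mapsto\oG_j+\hbar\sum_ka_{jk}(\hbar)\oG_k$, with polynomials $a_{jk}$ and $\wt g_k<\wt g_j$.
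\item[(b)] It can be chosen so that, with $\eps$ restored and $\Delta$, $T$ given by \eqref{eq:Delta}, \eqref{eq:T},
\begin{equation}\label{eq:main}
\oG_{1,1}=\og_{1,1}-i\hbar\,\Delta\og_{1,1}+\frac{i\hbar}2\sum_{k\ge0}\eps^{2k-2}\,T^{[2k]},
\end{equation}
and so that the $\oG_{\alpha,p}$ have densities satisfying
\begin{equation}\label{eq:rec}
\d_x(D-1)G_{\alpha,p+1}=\frac1\hbar[G_{\alpha,p},\oG_{1,1}],\qquad G_{\alpha,-1}=\eta_{\alpha\mu}u^\mu .
\end{equation}
\item[(c)] If $\gfr$ is simply laced, then $T^{[0]}=0$, and \eqref{eq:main} is exactly the quantum DR Hamiltonian of the Dubrovin--Saito CohFT.
\item[(d)] If $\gfr$ is not simply laced, then $T^{[0]}\ne0$, and no quantization is regular at $\eps=0$.
\end{itemize}
\end{theorem}

The recursion \eqref{eq:rec} determines each density from the previous one up to constants and Casimir densities. In types $BCFG$ the proof uses the following statement, proved in the next subsection.

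\begin{proposition}\label{prop:exist}
Let $\gfr$ be of type $BCFG$, and set $\wt\nu=h$. There are homogeneous densities $F_j\in\cA[\nu]$ whose integrals reduce to $\og_j$ modulo $\nu$ and commute for $[\cdot,\cdot]_0$, such that $F_{\alpha,-1}=g_{\alpha,-1}$, $\oF_{1,1}=\og_{1,1}-\frac\nu2T$ and
\[
\d(D_0-1)F_{\alpha,p+1}=[F_{\alpha,p},\oF_{1,1}]_0,\qquad D_0=\sum(s+1)u^\alpha_s\frac\d{\d u^\alpha_s}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that two homogeneous quantizations agree modulo $\hbar^n$, $n\ge1$. The differences of their coefficients of $\hbar^n$ solve (E$_0$) and have weights at most $\wt g_j-nh$. By Theorem \ref{thm:rigid} they lie in $\cH$, so a substitution as in (a) removes them. For each $j$ this process ends, which proves uniqueness.

Let $\gfr$ be simply laced. The quantum DR hierarchy is a homogeneous quantization, is polynomial in $\eps$, and satisfies \eqref{eq:rec} \cite{BR16}. Put $\oH=e^{-\nu\Delta}\oG_{1,1}$. It is linear in $\hbar$, because $|\hbar^2|>2h+2$. By Proposition \ref{prop:trace} and Theorem \ref{thm:rigid}, at $\eps=1$,
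\[
\oH=\og_{1,1}+\nu\big(-\tfrac12T+c'\og_{1,0}+\text{a Casimir}\big).
\]
The part $-\frac12T^{[0]}+c'\og_{1,0}$ would carry $\eps^{-2}$, so it vanishes. As $T$ does not involve $u^1$, we get $c'=0$ and $T^{[0]}=0$.

It remains to exclude the Casimir, which has negative $\deg$ when $\eps$ is restored. The rest of $\oH$ has $\deg=0$. By \eqref{eq:wick} the densities $F_p=e^{-\nu\Delta}G_{1,p}$ satisfy $\d(D-1)F_{p+1}=[F_p,\oH]_0$. Casimirs do not contribute to this bracket, and the bracket raises $\deg$ by exactly one. Also $D-1$ is injective on nonconstant terms divisible by $\hbar$. So $F_0$ and $F_1$ have $\deg=0$ up to constants. Hence so does $\oH=\oF_1$, and the Casimir is absent. Applying $e^{\nu\Delta}$ gives \eqref{eq:main}, because $\Delta T$ and $\Delta^2\og_{1,1}$ vanish in $\Lambda$ by weight. This proves (a), (b) and (c) in the simply laced case.

Let $\gfr$ be of type $BCFG$, and put $G_j=e^{\nu\Delta}F_j$ with $F_j$ from Proposition \ref{prop:exist}. With $\eps$ restored, $F_j$ has $\deg=0$, so $DF_j=D_0F_j$. Existence and (b) now follow from \eqref{eq:wick}. For (d), take the normalized solution of (E$_1$) with $Q_{1,1}=-\frac12T$. Its components of differential degree zero satisfy \eqref{eq:P}. If $T^{[0]}=0$, then $u^\mu\,\d^2Q^{[0]}_{\alpha,0}/\d u^\mu\d u^\beta=0$, so $Q_{\alpha,0}^{[0]}=0$ and $\circ_\tau=\circ$. This contradicts Proposition \ref{prop:local}. The last claim of (d) is Theorem \ref{thm:nogo}.
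\end{proof}

\subsection{Existence in types $BCFG$}
We use the following theorem of Feigin and Frenkel \cite[Sections 4.6, 4.7]{FF96}, written in our coordinates by means of (H3). There is a graded vertex algebra $\cW$ over $\mbC[[b]]$, free of finite rank in each weight, whose classical limit at $b=0$ is $(\cA,K)$. Moreover there are homogeneous elements $I_j\in\cW$, reducing to $g_j$, whose integrals $\overline I_j$ commute.

\begin{proof}[Proof of Proposition \ref{prop:exist}]
\emph{Step 1: degeneration of $\cW$.} Lift the $u^\alpha$ to homogeneous elements $U^\alpha\in\cW$. The ordered monomials in the $\d^sU^\alpha$ form a basis. Put $\lambda=\nu/b$ and $\widehat U^\alpha=U^\alpha-\delta^\alpha_1\lambda$. Let $\cW'\subset\cW\otimes\mbC((b))[\nu]$ be the $\mbC[[b]][\nu]$-span of the ordered monomials in the $\d^s\widehat U^\alpha$.

A singular term in the product of two generators is $b$ times an element $P(U)$ of weight less than $2h$. So $P$ is at most linear in $U^1$ and its derivatives, and
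\[
bP(U)=bP(\widehat U)+\nu(\d_eP)(\widehat U)\in\cW',
\]
where $\d_e$ acts formally on ordered monomials. The standard reordering argument \cite{DK05} shows that $\cW'$ is a vertex subalgebra. Since $\d_eK=\eta\d$, the quotient $\cW'/b\cW'$ is the Heisenberg vertex algebra $\cA[\nu]$ with propagator $\nu\eta/z^2$. Let $\Lambda'$ be $\cW'$ modulo derivatives and scalars. It has no $b$-torsion, since $\d$ is injective on $\cA/\mbC$. Its reduction modulo $b$ is $\Lambda[\nu]$ with the bracket $\nu[\cdot,\cdot]_0$.

\emph{Step 2: commuting functionals.} Intersect $\Lambda'$ with the $\mbC((b))[\nu]$-span of the $\overline I_j$, reduce modulo $b$, and saturate with respect to $\nu$. We get a graded $\mbC[\nu]$-submodule $\cJ\subset\Lambda[\nu]$ which is commutative for $[\cdot,\cdot]_0$. The intersection is a direct summand of $\Lambda'$ in each weight. So in each weight $\dim\cJ\ge\dim\cH[\nu]$.

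We claim that $\cJ$ contains lifts of $\og_{1,1}$ and the $\og_{\alpha,0}$. For these indices $(\alpha,p)$, (H1) and Taylor's formula give, up to scalars,
\[
\sum_{n=0}^{p+1}\frac{(-\lambda)^n}{n!}I_{\alpha,p-n}=g_{\alpha,p}(\widehat U)+b\big(s_0+\lambda s_1+\lambda^2s_2\big).
\]
Here $s_n$ is a $\mbC[[b]]$-combination of ordered monomials in $\widehat U$ of weight at most $2h+2-nh$. Thus $s_2$ is a scalar or a multiple of $I_{1,-1}$, and we may subtract that term. The rest lies in $\cW'$ and reduces to $g_{\alpha,p}+\nu s_1|_{b=0}$, as claimed.

By Lemma \ref{lem:cons} we now have $\cJ/\nu\cJ\subset\cH$, and the dimension bound forces equality. The same lemma shows that $\cJ$ is the whole centralizer of these $N+1$ lifts. For weight reasons $\cJ$ contains the Casimirs and $\og_{1,0}$, and the coefficient of $\nu^2$ in a homogeneous lift of $\og_{1,1}$ is a Casimir. So by Proposition \ref{prop:trace} and Theorem \ref{thm:rigid}, it contains $\oH=\og_{1,1}-\frac\nu2T$.

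The derivation $\d_e$ sends $\oH$ to $\og_{1,0}$ and the lifts of $\og_{\alpha,0}$ to Casimirs. These images are central, so $\d_e$ preserves $\cJ$. It is onto modulo $\nu$, hence onto. We can therefore choose homogeneous lifts $\oF_j\in\cJ$ of the $\og_j$ with $\d_e\oF_{\alpha,p+1}=\oF_{\alpha,p}$ and $\oF_{1,1}=\oH$.

\emph{Step 3: densities.} Fix $\alpha$ and omit it. Let $\d_*=\d/\d u^1_1$, so that $[\d_*,\d]=\d_e$. For $p\ge-2$ put
\[
F_p=\sum_{n\ge0}\frac{(-\d)^n\d_*^n}{n!}\,\frac{\delta\oF_{p+n+1}}{\delta u^1}.
\]
The sum is finite by weight. For $p\ge-1$ it is a density of $\oF_p$, while $F_{-2}$ is a constant. We have $\d_eF_{p+1}=F_p$, and $\d_*F_p=0$ by telescoping.

The bracket $[\cdot,\cdot]_0$ is invariant under the shift $u^1\mapsto u^1+cx$, whose generator is $x\d_e+\d_*$. By (H1) this generator sends $\oH$ to $\int\frac x2\eta_{\beta\mu}u^\beta u^\mu dx$, which acts on densities as $x\d+D_0$. Hence, for any density $f$,
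\[
\d_e[f,\oH]_0=[\d_ef,\oH]_0+\d f,\qquad\d_*[f,\oH]_0=[\d_*f,\oH]_0+D_0f .
\]
It follows that $Y_p=[F_p,\oH]_0-\d(D_0-1)F_{p+1}$ satisfies $\d_eY_{p+1}=Y_p$ and $\d_*Y_p=0$. Each $Y_p$ lies in the image of $\d$: its integral vanishes, and it has no constant term because its weight is odd and $h$ is even.

Suppose that $Y_{p+1}=\d^nz$ with $n\ge1$. Then $0=\d\,\d_*Y_{p+1}=\d^{n+1}\d_*z+nY_p$. By induction every $Y_p$ lies in the image of every power of $\d$, so $Y_p=0$. Finally, $Y_{-2}=0$ shows that $F_{-1}$ equals $g_{\alpha,-1}$ up to a constant, which we drop.
\end{proof}

\subsection{The quantum $B_3$ and $G_2$ hierarchies}
We make \eqref{eq:main} explicit for the two foldings of \cite{dCR19}, using the coordinates and the $D_4$ Hamiltonians of that paper. Write $z=u^2$ and $w=u^3$. Applying \eqref{eq:Delta} to the classical $D_4$ Hamiltonian gives
\[
\Delta\og_{1,1}=\int\Big(\frac{u^1}6+\frac{w^3}{432}+\eps^2\Big(\frac{w^2}{540}-\frac{w_1^2}{108}\Big)+\eps^4\frac{13w}{9072}\Big)dx .
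\]
This reproduces five of the seven quantum terms found in \cite{dCR19}. By Theorem \ref{thm:main}(c), the other two give $\frac12T=\int\big(\frac1{144}ww_1^2-\frac1{135}w_2^2\big)dx$.

On the locus $u^4=0$, the operator $A$ of $D_4$ is the direct sum of that of $B_3$ and the scalar operator $\frac3{28}S$, where $S=\d(\d^6+\d^2p\,\d^2+\d\,q\,\d+r)$ and
\begin{gather*}
p=\tfrac73w,\qquad q=\tfrac{14}3z+\tfrac{14}9w^2+\tfrac{35}9w_2,\\
r=\tfrac{28}3u^1+\tfrac{28}9zw+\tfrac7{27}w^3+\tfrac{28}{27}w_1^2+\tfrac{56}{27}ww_2+\tfrac{14}3z_2+\tfrac{35}{27}w_4 .
\end{gather*}
On the locus $u^2=u^4=0$ it is the direct sum of that of $G_2$ and two copies of this block. The trace in \eqref{eq:T} is additive over blocks, and expanding the logarithm gives
\[
7\Tr(S\Theta_S)=\int\Big(pr+\frac{q^2}2-\frac{p^2q}2+\frac{p^4}{12}+\frac{13}6p_xq_x-\frac{17}{12}pp_x^2+\frac{101}{60}p_{xx}^2\Big)dx .
\]
Subtracting the blocks, we find that $\oG_{1,1}-\og_{1,1}+i\hbar\Delta\og_{1,1}$ equals
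\begin{align*}
B_3:\quad&i\hbar\int\Big(-\frac1{\eps^2}\Big(\frac{zw^2}{72}+\frac{w^4}{2592}\Big)+\frac{z_1w_1}{24}+\frac{ww_1^2}{96}-\frac{7\eps^2}{864}w_2^2\Big)dx,\\
G_2:\quad&i\hbar\int\Big(-\frac{w^4}{1296\,\eps^2}+\frac{ww_1^2}{72}-\frac{19\eps^2}{2160}w_2^2\Big)dx .
\end{align*}
Here $\og_{1,1}$ is the restriction of the $D_4$ Hamiltonian, and $\Delta$ involves only the remaining variables.

\end{document}
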